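# The finite-size correction in random Euclidean matching

Claude

*Autonomous unpublished manuscript*

**Abstract.** Caracciolo, Lucibello, Parisi and Sicuro predicted the first two terms of the expected quadratic cost of matching $n$ random points on a flat torus. We prove their prediction, with a power-saving error, for the bipartite problem in dimensions two and three and for the semi-discrete problem in every dimension $d\ge2$. In particular, the expected total cost of two-dimensional bipartite matching, minus $\frac1{2\pi}\log n$, converges. The limit is a universal constant plus twice the Robin constant of the torus.

## 1. Introduction

Let $\Lambda_0\subset\mathbb R^d$, $d\ge2$, be a lattice of covolume one. Let $\mu_n,\mu_n'$ be the empirical measures of two independent samples $(X_i)$, $(Y_i)$ of $n$ uniform points on $\mathbb R^d/\Lambda_0$. The semi-discrete and bipartite matching costs are
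$$\mathcal W_{n,1}=W_2^2(\mu_n,dx),\qquad \mathcal W_{n,2}=W_2^2(\mu_n,\mu_n')=\min_{\sigma\in S_n}\frac1n\sum_i|X_i-Y_{\sigma(i)}|^2 .$$
The second index, denoted $\kappa$, is the number of random samples.

For a lattice $\Lambda$, let $G$ be the mean-zero Green function of $-\Delta$ on $\mathbb R^d/\Lambda$. Let $\Gamma$ be the fundamental solution on $\mathbb R^d$, with $\Gamma=-\frac1{2\pi}\log|x|$ if $d=2$. The *Robin constant* is $\mathcal R(\Lambda)=\lim_{x\to0}(G-\Gamma)(x)$.

**Theorem 1.** *There are constants $c_{d,\kappa}$ and $\delta=\delta(d)>0$, independent of $\Lambda_0$, such that the following hold.*

*(a) For $d=2$ and $\kappa\in\{1,2\}$,*
$$\mathbb E\,\mathcal W_{n,\kappa}=\frac{\kappa\log n}{4\pi n}+\frac{c_{2,\kappa}+\kappa\,\mathcal R(\Lambda_0)}{n}+O(n^{-1-\delta}).$$

*(b) For $d=3$ and $\kappa\in\{1,2\}$, and for all $d\ge4$ and $\kappa=1$,*
$$\mathbb E\,\mathcal W_{n,\kappa}=\frac{c_{d,\kappa}}{n^{2/d}}+\frac{\kappa\,\mathcal R(\Lambda_0)}{n}+O(n^{-1-\delta}).$$

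*If $\kappa=1$, any $\delta<1/d$ is allowed in (a) and (b).*

The Robin constant is classical. For $d\ge3$ one has $2\mathcal R(\mathbb Z^d)=\zeta_d(1)/(2\pi^2)$, where $\zeta_d(s)$ is the analytic continuation of $\sum_{k\ne0}|k|^{-2s}$. This is the coefficient predicted in [CLPS]. For a two-dimensional torus of modulus $\tau$, one has $\mathcal R=-\frac1{2\pi}\log\big(2\pi\sqrt{\operatorname{Im}\tau}\,|\eta_{\rm D}(\tau)|^2\big)$, where $\eta_{\rm D}$ is Dedekind's function. Thus (a) also proves, for flat tori, the dependence on the geometry predicted in [BCC+].

The proof gives two further results.

**Theorem 2.** *(a) For $d\in\{2,3\}$ and $\kappa\in\{1,2\}$, with independent standard Gaussians $N_k$,*
$$n(\mathcal W_{n,\kappa}-\mathbb E\mathcal W_{n,\kappa})\Longrightarrow\kappa\sum_{k\in\Lambda_0^*\setminus\{0\}}\frac{N_k^2-1}{4\pi^2|k|^2}.$$

*(b) Let $d\ge2$ and let $T_n$ be the optimal map from $dx$ to $\mu_n$. For every smooth vector field $\xi$, every $\varepsilon>0$ and every $p<\infty$,*
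$$\Big\|\int\xi\cdot(T_n-\mathrm{id}-\nabla G*\mu_n)\,dx\Big\|_{L^p(\mathbb P)}=O(n^{-1/2-1/d+\varepsilon}).$$

### Previous results

For $d=2$, the order $\log n/n$ is due to Ajtai, Komlós and Tusnády [AKT], and the leading constant to Ambrosio, Stra and Trevisan [AST]. The best bounds on $n\mathbb E\mathcal W_{n,\kappa}-\frac{\kappa}{4\pi}\log n$ were:

- $O(\sqrt{\log n\log\log n})$ for $\kappa=2$, by Ambrosio and Glaudo [AG];
- $O(\log\log n)$ for $\kappa=1$, by Goldman, Huesmann and Otto [GHO], who state convergence as a conjecture.

For $d\ge3$, the leading constant was obtained in [BB, DSS, GT]; see [HW] for its independence of boundary conditions. To our knowledge, the second term had not been established in any dimension $d\ge2$.

Goldman and Huesmann [GH] proved that the semi-discrete displacement converges to the curl-free Gaussian free field for $d=2,3$, and expected the same for $d>3$. Theorem 2(b) and the central limit theorem give this convergence for $\sqrt n(T_n-\mathrm{id})$ in every dimension, at the macroscopic scale and for finite-dimensional distributions. For $\kappa=1$ on the standard torus, Theorem 2(a) is due to Feng and Mordant [FM]; the bipartite case is new. Feng [Fe] proved a central limit theorem for $\kappa=1$ and $d\ge5$.

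We do not prove Theorem 1(b) for the bipartite problem in dimensions $d\ge4$, and we do not evaluate $c_{d,\kappa}$.

### Method

At unit density on a torus of size $L$, we subtract from the cost its linearization, a Coulomb energy. This accounts for the logarithm and the Robin constant. The task is to show that the mean of the remainder $\mathcal E$ is proportional to the volume up to $o(L^2)$. For $d\ge3$ this is smaller than a surface term.

For $d\le3$ we first prove that Kantorovich potentials are uniformly close to the Coulomb potential, with stretched exponential probability (§3). This allows us to condition on the large-scale density and so prescribe the shape of the potentials. Potentials on different tori can then be made to cross, and crossing potentials can be glued at no cost by taking maxima and minima (§4). For the semi-discrete problem in general dimension, we compare a torus with its finite covers using a deterministic Green function estimate (§5).

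## 2. Preliminaries

### The renormalized cost

Fix a compact set $\mathcal K\subset GL_d(\mathbb R)$. We consider lattices $\Lambda=LB\mathbb Z^d$ with $B\in\mathcal K$, $L$ large, and **integer covolume** $n$. Put $\mathbb T=\mathbb R^d/\Lambda$. Constants may depend on $d$ and $\mathcal K$.

A *uniform sample* is a pair $(\mu,\nu)$ with $\mu=\sum_{i\le n}\delta_{X_i}$, and with $\nu=dx$ if $\kappa=1$ or $\nu=\sum_{i\le n}\delta_{Y_i}$ if $\kappa=2$. All points are independent and uniform on $\mathbb T$.

Call a pair of functions $(\phi,\psi)$ *admissible* if $\phi(x)-\psi(y)\le\frac12|x-y|^2$ for all $x,y$. For measures of mass $n$, Kantorovich duality says
$$F(\mu,\nu):=\tfrac12W_2^2(\mu,\nu)=\max_{\text{admissible}}J(\phi,\psi),\qquad J(\phi,\psi)=\int\phi\,d\mu-\int\psi\,d\nu .$$
A *potential* is the first component of a maximizing pair with
$$\phi(x)=\min_y\big(\psi(y)+\tfrac12|x-y|^2\big),\qquad\psi(y)=\max_x\big(\phi(x)-\tfrac12|x-y|^2\big).$$
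We fix a measurable choice of potential. If $\operatorname{Lip}\phi\le D$, then $0\le\psi-\phi\le D^2/2$, and optimal plans move mass by at most $D$.

Fix a radial probability density $\eta\in C_c^\infty(B_1)$. Put $\eta_s=s^{-d}\eta(\cdot/s)$, $g=\eta*\eta*G$ and $\Gamma_\eta=\eta*\eta*\Gamma$. Then $|\nabla^jg(x)|\lesssim(1+|x|)^{2-d-j}$, with an extra factor $\log L$ if $d=2$ and $j=0$. Since $G-\Gamma$ is smooth and even near $0$, scaling gives
$$g(x)=\Gamma_\eta(x)+\mathcal R(\Lambda)+O\big((1+|x|^2)L^{-d}\big)\qquad(|x|\le cL).\tag{2.1}$$
Define
$$Q(\sigma)=\tfrac12\iint g(x-y)\,d\sigma(x)\,d\sigma(y)\ge0,\qquad \mathcal E(\mu,\nu)=F(\mu,\nu)-Q(\mu-\nu).$$
Set $\theta(\Lambda)=\mathbb E\mathcal E/n$ for a uniform sample. By independence,
$$\mathbb EF/n=\theta(\Lambda)+\tfrac\kappa2\,g(0).\tag{2.2}$$
Finally, let $h=g*(\mu-\nu)$ and $w=\phi-h$. Using the potential of $(\mu,\nu)$ as a competitor for $(\mu',\nu)$ and expanding $Q$, we get
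$$\mathcal E(\mu',\nu)-\mathcal E(\mu,\nu)\ge\int w\,d(\mu'-\mu)-Q(\mu'-\mu).\tag{2.3}$$

### Stochastic domination

Let $Z$ be bounded by a power of $L$, and let $a\ge L^{-C}$ be deterministic. We write $Z\prec a$, or $Z=O_\prec(a)$, if for each $\varepsilon>0$ there is $c>0$, independent of $\mathcal K$, such that
$$\mathbb P(|Z|>L^\varepsilon a)\le e^{-L^c}\quad\text{for all large }L,$$
uniformly in the remaining parameters. Equivalently, for each $\varepsilon$ there is such a $c$ with $\|Z\|_p\le L^\varepsilon a$ for $p=L^c$ and large $L$.

This relation is preserved by products, by conditional expectations, and by sums and maxima of polynomially many terms. For fields with polynomially bounded Lipschitz constants, a net therefore turns pointwise bounds into uniform ones. We use two standard inequalities.

**(B)** A sum of independent centered variables bounded by $b$, with total variance at most $s^2$, is $\prec s+b$. This is Bernstein's inequality.

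**(M)** Let $Z$ be a function of polynomially many variables that are independent given a $\sigma$-field $\mathcal G$. Suppose that, given $\mathcal G$, only $O_\prec(N)$ of them are non-constant, and that resampling any one of them changes $Z$ by $O_\prec(a)$. Then $Z-\mathbb E[Z|\mathcal G]\prec a\sqrt N$.

To see (M), note that the martingale differences satisfy $\Delta_i\prec a$, so $\sum\Delta_i^2\prec Na^2$. Then apply Burkholder's inequality $\|\sum\Delta_i\|_p\le p\|(\sum\Delta_i^2)^{1/2}\|_p$.

**Lemma 2.1.** *Let $\mu$ consist of $n$ unit atoms, each uniformly distributed, grouped in independent clusters of bounded size. Then $W_\infty(\mu,dx)\prec1$.*

*Proof.* Let $s=L^\varepsilon$, $\rho=\eta_s*\mu$ and $b=-\nabla G*\rho$. By (B), $\|\rho-1\|_\infty\prec s^{-d/2}$ and $\|b\|_\infty\prec1$. Since $\operatorname{div}b=\rho-1$, on the event $\min\rho\ge\frac12$ the flow of $b/((1-t)\rho+t)$, $0\le t\le1$, carries $\rho\,dx$ to $dx$. This is the Dacorogna–Moser construction, as used in [AST]. On that event $W_\infty(\mu,dx)\le s+2\|b\|_\infty$. ∎

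The next lemma is close to the displacement bound of Goldman, Koch and Trevisan [GKT] for $d\ge3$. We give a short proof of the form we need.

**Lemma 2.2.** *If $W_\infty(\mu,dx)$ and $W_\infty(\nu,dx)$ are at most $\lambda$, where $\lambda\ge1$, then every potential satisfies $\operatorname{Lip}\phi\lesssim\lambda\log L$.*

*Proof.* Let $D=\operatorname{Lip}\phi$; we may assume $D\ge\lambda$. Lift everything to $\mathbb R^d$. The function $u=|x|^2/2-\phi$ is convex, and an optimal plan $\pi$ is supported in the graph of $\partial u$.

*Step 1. For each $M\ge1$ there is $\varepsilon_M>0$ such that, if $\lambda\le\varepsilon_MD$, then $\nabla\phi$ oscillates by at most $D/4$ on every ball of radius $MD$.*

Otherwise, translate and rescale a sequence of counterexamples so that $D=1$, $\lambda\to0$, $\phi(0)=0$ and the ball is $B_M$. Along a subsequence, the convex functions converge locally uniformly to some $u$, and the plans converge vaguely. Displacements are bounded, so the limit plan has both marginals equal to Lebesgue measure. It is supported in the graph of $\partial u$.

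Almost every $y$ lies in $\partial u(x)$ for exactly one $x$. Hence $|\partial u(E)|=|E|$ for all Borel sets $E$. Entire convex Alexandrov solutions of $\det\nabla^2u=1$ are quadratic polynomials (Jörgens, Calabi, Pogorelov, Caffarelli; see [Fi, Ch. 4]). The limit $\phi$ is Lipschitz, so it is affine. Gradients of convex functions converge locally uniformly when the limit is $C^1$, and we have a contradiction.

*Step 2. For $s=MD$, one has $\|\eta_s*\nabla\phi\|_\infty\le C_0(\lambda\log L+D/M)$, with $C_0\ge1$ independent of $M$.*

Glue $\pi$ to a $W_\infty$-optimal coupling of $dx$ and $\mu$. This gives triples $(z,x,y)$ in which $z$ has Lebesgue marginal, $|z-x|\le\lambda$ and $y\in\partial u(x)$. Then
$$|x-y-\nabla\phi(z)|\le\lambda+\omega(z),\qquad\omega(z):=\operatorname{diam}\partial u(\bar B_\lambda(z))\lesssim\lambda^{1-d}\,\Delta u(B_{3\lambda}(z)).$$
The last bound follows from the interior Lipschitz estimate for convex functions, Poincaré's inequality, and $|\nabla^2u|\le\Delta u$. Testing $\Delta u=d-\Delta\phi$ with a cutoff gives $\Delta u(B_{4D})\lesssim D^d$. So $\omega$ has average $O(\lambda)$ on every ball of radius $D$.

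Let $f=\partial_k(G*\eta_s)(\cdot-x_0)$, so that $|\nabla^jf(z)|\lesssim(s+|z-x_0|)^{1-d-j}$. The $W_\infty$ bounds give $|\int f\,d(\mu-\nu)|\lesssim\lambda\log L$. On the other hand,
$$f(x)-f(y)=\nabla f(z)\cdot(x-y)+O\big(D^2(s+|z-x_0|)^{-d-1}\big).$$
Integrating over one period,
$$\int f\,d(\mu-\nu)=\int\nabla f\cdot\nabla\phi+O(\lambda\log L+D^2/s).$$
Since $\int\nabla f\cdot\nabla\phi=-\eta_s*\partial_k\phi(x_0)$, Step 2 follows.

Take $M=4C_0$. Either $D<\lambda/\varepsilon_M$, or the two steps give $D\le D/2+C_0\lambda\log L$. ∎

For a uniform sample, the two lemmas and (B) give
$$W_\infty(\mu,dx)+W_\infty(\nu,dx)+\operatorname{Lip}\phi+\|\nabla h\|_\infty+\|\nabla^2h\|_\infty\prec1.\tag{2.4}$$
In particular, all balls of radius $s\ge1$ have mass $\prec s^d$.

## 3. Uniform linearization of the potential

In §§3–4 we take $d\in\{2,3\}$, $\kappa\in\{1,2\}$ and $\beta=2-d/2$. The typical size of $h$ is $L^\beta$, and $Q(\mu-\nu)$ fluctuates by $L^2$. The next result gains a power over both.

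**Proposition 3.1.** *For a uniform sample, $\operatorname{osc}w\prec L^{6\beta/7}$ and $\mathcal E-\mathbb E\mathcal E\prec L^{2-\beta/7}$.*

The idea is that a smooth change of sampling density can be produced in two ways. Resampling points changes $\mathcal E$ by at least an amount that is read off from $w$. Moving points along a gradient field barely changes $\mathcal E$. The latter fact is a version of the statistical tilt symmetry of disordered systems.

*Proof.* Consider the statement
$$\mathrm H(\alpha):\qquad\sup_{|x-y|\le s}|w(x)-w(y)|\prec s^\alpha\quad\text{for }s\ge1 .$$
By (2.4), $\mathrm H(1)$ holds. We will prove that, for $6\beta/7\le\alpha\le1$,
$$\mathrm H(\alpha)\ \Longrightarrow\ \mathrm H(\alpha'),\qquad\alpha'=\frac\beta2+\frac{5\alpha}{12}.\tag{3.1}$$
The iterates converge to $6\beta/7$. Since $\prec$ allows a factor $L^\varepsilon$, this gives $\mathrm H(6\beta/7)$.

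Apply (2.3) in both directions and use $Q(\delta_x-\delta_y)\lesssim\log L$. This shows that, under $\mathrm H(\alpha)$,
$$\text{uniform samples differing by a move of one atom by at most }s\text{ have values of }\mathcal E\text{ differing by }O_\prec(s^\alpha).\tag{3.2}$$
For atoms of $\nu$ we use symmetry. The second assertion therefore follows from $\mathrm H(6\beta/7)$ and (M).

Assume $\mathrm H(\alpha)$. Let $\ell$ exceed a large constant $\ell_0$. Let $U$ be a cube of side $2\ell$ embedded in $\mathbb T$, or let $U=\mathbb T$ and $\ell=L$. Put
$$a=\ell^{\alpha'},\qquad\Omega=a^2\ell^{d-2}=\ell^{d/2+5\alpha/6}.$$
Let $v\in C_c^\infty(U)$ be deterministic, with $|\nabla^jv|\lesssim a\ell^{-j}$ for $j\le3$. We claim that
$$\int w\,\Delta v\prec\Omega.\tag{3.3}$$
In Steps 1–3 the measure $\nu$ is never changed, and we omit it from the arguments of $F$ and $\mathcal E$.

*Step 1: resampling.* The map $S=\mathrm{id}+\nabla v$ is a diffeomorphism equal to the identity outside $U$. The density of $S_\#dx$ is $p=1-\Delta v+O(a^2\ell^{-4})$. Choose $\tau=Ca\ell^{-2}$ with $\|p-1\|_\infty\le\tau\le1$.

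Independently with probability $\tau$, replace each $X_i\in U$ by a fresh point with density $(1+(p-1)/\tau)/|U|$ on $U$. The resulting points $X_i'$ are independent with density $p/n$. Call their counting measure $\mu'$, and put $\mu''=(S^{-1})_\#\mu'$. Then $(\mu'',\nu)$ is a uniform sample.

Let $\mathbb E'$ denote expectation given the original sample. Then
$$\bar\sigma:=\mathbb E'(\mu'-\mu)=\mathbf 1_U\Big(\frac{\mu(U)}{|U|}(p-1+\tau)\,dx-\tau\mu\Big).$$
Subtract a constant from $w$ so that $\sup_U|w|\prec\ell$. By (B), $\mu(U)/|U|-1\prec\ell^{-d/2}$. Also $\int_Uw\,(dx-d\mu)\prec\ell^d$. Indeed, in the coupling given by (2.4), pairs inside $U$ contribute $O_\prec(1)$ per unit mass, and pairs crossing $\partial U$ have total mass $\prec\ell^{d-1}$. Since $\tau\ell^d\lesssim\Omega$, it follows that
$$\int w\,d\bar\sigma=-\int w\,\Delta v+O_\prec(\Omega).$$
Conditional independence and the bounds on $g$ and on the mass of balls give
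$$\mathbb E'Q(\mu'-\mu)\le Q(\bar\sigma)+C\tau\mu(U)\log L\prec\tau^2\ell^{d+2}+\tau\ell^d\lesssim\Omega .$$
Hence (2.3) yields
$$-\int w\,\Delta v\le\mathbb E'[\mathcal E(\mu')-\mathcal E(\mu)]+O_\prec(\Omega).\tag{3.4}$$

*Step 2: deformation.* We show that every uniform sample satisfies
$$\mathcal E(S_\#\mu)\le\mathcal E(\mu)+O_\prec(\Omega).\tag{3.5}$$
Push an optimal plan $\pi$ forward by $S$ in its first variable. By (2.4) and Taylor's formula,
$$F(S_\#\mu)-F(\mu)\le\int\Big(\nabla v(x)\cdot(x-y)+\tfrac12|\nabla v(x)|^2\Big)d\pi=\int v\,d(\mu-\nu)+O_\prec(\Omega).$$
By convexity of $Q$,
$$Q(S_\#\mu-\nu)-Q(\mu-\nu)\ge\int(h\circ S-h)\,d\mu=\int\nabla h\cdot\nabla v\,d\mu+O_\prec(\Omega).$$
Moreover,
$$\int\nabla h\cdot\nabla v\,dx=\int\eta*\eta*v\,d(\mu-\nu)=\int v\,d(\mu-\nu)+O_\prec(\Omega).$$
So it suffices to prove
$$\int\nabla h\cdot\nabla v\,(d\mu-dx)\prec a\ell^{d/2-1},\tag{3.6}$$
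since the right side is at most $\Omega$.

Let $\zeta$ be a vector field independent of $(X_i)_{i\in I}$, with $\|\zeta\|_\infty\prec1$. Applying (B) conditionally on $\zeta$,
$$\sum_{i\in I}\int\zeta\cdot\nabla v\,d\big(\delta_{X_i}-\tfrac{dx}n\big)\prec a\ell^{d/2-1}.$$
This handles the contribution of $\nu$ to $h$. The contribution of $\mu$ is $\sum_{i,j}k_{ij}$, where
$$k_{ij}=\int\nabla g(\cdot-X_j)\cdot\nabla v\,d\big(\delta_{X_i}-\tfrac{dx}n\big).$$
The off-diagonal sum is four times the average of $\sum_{i\in I,\,j\notin I}k_{ij}$ over a uniformly random subset $I$. It obeys the same bound, by taking $\zeta=\sum_{j\notin I}\nabla g(\cdot-X_j)$. Since $\nabla g(0)=0$, the diagonal sum is $-n^{-1}\int(\nabla g*\mu)\cdot\nabla v\prec a/\ell$. This proves (3.6), and hence (3.5).

Applied to $\mu''$, (3.5) says that $\mathcal E(\mu')\le\mathcal E(\mu'')+O_\prec(\Omega)$.

*Step 3: comparing $\mu''$ with $\mu$.* Divide $U$ into $O(\ell^{d/6})$ congruent parallelepipeds $P$ with sides of order $\rho=\ell^{5/6}$. The difference $\mu''(P)-\mu(P)$ is a sum of independent centered terms. The $i$-th term vanishes unless point $i$ was resampled into or out of $P$, or $X_i'$ lies within $\|\nabla v\|_\infty\lesssim1$ of $\partial P$. The variance is thus $O(\tau\rho^d+\rho^{d-1})=O(\rho^{d-1})$. By (B),
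$$N:=\sum_P|\mu''(P)-\mu(P)|\prec\ell^{d/6}\rho^{(d-1)/2}=\begin{cases}\ell^{3/4},&d=2,\\ \ell^{4/3},&d=3.\end{cases}$$

In each $P$ take a fresh sequence of independent uniform points. Form $\hat\mu$ and $\hat\mu''$ by using the first $\mu(P)$, respectively $\mu''(P)$, of them, and keeping the common points outside $U$. Together with $\nu$, both are uniform samples.

Condition on $\nu$, on the points outside $U$, and on the cell of each remaining point. By (3.2) and (M), $\mathcal E$ is within $O_\prec(\ell^{d/2}\rho^\alpha)=O_\prec(\Omega)$ of its conditional mean. That mean is the same for $\mu$ and $\hat\mu$, and likewise for $\mu''$ and $\hat\mu''$. Thus
$$\mathcal E(\mu)-\mathcal E(\hat\mu)\prec\Omega,\qquad\mathcal E(\mu'')-\mathcal E(\hat\mu'')\prec\Omega.$$
By (2.3) and $\mathrm H(\alpha)$ for the sample $\hat\mu''$,
$$\mathcal E(\hat\mu'')-\mathcal E(\hat\mu)\le N\,O_\prec(\ell^\alpha)+Q(\hat\mu''-\hat\mu).$$
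The first term is $\prec\Omega$, because $N\prec\ell^{d/2-1/6}$. Given $\mu,\mu'',\nu$, the $N$ atoms of $\hat\mu''-\hat\mu$ are independent and uniform in their cells. So the conditional mean of the second term is $O((N^2\rho^{2-d}+N)\log L)$. This is $\prec\ell^{3/2}$ for $d=2$ and $\prec\ell^{11/6}$ for $d=3$. Since $\alpha\ge6\beta/7$, we have $\Omega\ge\ell^{12/7}$ and $\Omega\ge\ell^{13/7}$ respectively.

We conclude that $\mathbb E'[\mathcal E(\mu'')-\mathcal E(\mu)]\le O_\prec(\Omega)$. With (3.4) and Step 2, this bounds $-\int w\Delta v$ from above. Replacing $v$ by $-v$ proves (3.3).

*Step 4: summing over scales.* By Newton's theorem, $\eta_{1/2}-\eta=\Delta v_0$ for some $v_0\in C_c^\infty(B_1)$. Apply (3.3) to $a\,v_0((\cdot-z)/\ell)$ and to $a\,(\partial_jv_0)((\cdot-z)/\ell)$. For $w_\ell=w*(\eta_{\ell/2}-\eta_\ell)$ this gives
$$\|w_\ell\|_\infty+\ell\|\nabla w_\ell\|_\infty\prec\ell^{\alpha'}$$
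for all dyadic $\ell$ between $\ell_0$ and some $\ell_1\asymp L$.

Next take $U=\mathbb T$ and use $v=aL^{d-2}(G*\eta_{\ell_1})(\cdot-z)$ and $L\partial_jv$. This gives the same bound, with $\ell=L$, for $w*\eta_{\ell_1}$ minus its mean. Scales below $\ell_0$ contribute $O_\prec(1)$ by (2.4). Since $\sum_\ell\ell^{\alpha'}\min(1,s/\ell)\lesssim s^{\alpha'}$, we obtain $\mathrm H(\alpha')$. This proves (3.1). ∎

## 4. Cutting and regluing tori

**Proposition 4.1.** *Let $d\in\{2,3\}$. There is $\delta_0=\delta_0(d)>0$ with the following property. Suppose that $\Lambda,\Lambda'$ have integer covolumes and have bases in $L\mathcal K$ that differ only by a positive rescaling of one vector. Then*
$$|\theta(\Lambda)-\theta(\Lambda')|\lesssim L^{2-d-\delta_0}.$$

*Proof.* Call the basis $b_1,\dots,b_d$, with $b_1$ the rescaled vector. For integers $m\asymp L^d$, let $f(m)$ be the value of $\mathbb E\mathcal E$ on the torus of volume $m$ obtained by rescaling $b_1$. We will show that
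$$f(m_0+m_1)=f(m_0)+f(m_1)+O(L^{2-\delta_0})\qquad(m_0,m_1\asymp L^d).\tag{4.1}$$

This suffices. It implies $2f(m)=f(m-j)+f(m+j)+O(L^{2-\delta_0})$. Take an integer interval $[m_-,m_+]$ containing both covolumes, with $m_\pm\asymp L^d$ and $m_+\ge2m_-$. Let $\tilde f$ be $f$ minus its affine interpolant at the endpoints. At a maximum point $m$ of $|\tilde f|$, choose $j$ to be the distance to the nearest endpoint. This gives
$$2\max|\tilde f|\le\max|\tilde f|+O(L^{2-\delta_0}).$$
So $f$ is affine up to $O(L^{2-\delta_0})$. By (4.1) with $m_0=m_1=m_-$, it is linear up to the same error.

*Step 1: six tori.* A *block* is a slab $\{t_1b_1+\dots+t_db_d:0\le t_1<t\}$ in the cylinder $\mathbb R^d/(\mathbb Zb_2+\dots+\mathbb Zb_d)$. A cyclic word in blocks defines a flat torus, by gluing with translations parallel to $b_1$.

Take blocks $M_0,M_1$ of volume $q=\lfloor\min(m_0,m_1)/2\rfloor$ and blocks $A_i$ of volume $m_i-q$. Consider two families of tori:
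$$\mathrm I:\ A_0M_0,\ \ A_0M_1,\ \ A_1M_0,\ \ A_1M_1;\qquad\qquad\mathrm{II}:\ A_0M_0A_1M_1,\ \ A_0M_1A_1M_0 .$$
In each family, every block occurs twice, and each of the eight ordered junctions $A_i|M_j$, $M_j|A_i$ occurs once. The sums of $f$ over the two families are $2f(m_0)+2f(m_1)$ and $2f(m_0+m_1)$.

*Step 2: conditioning.* By (2.4) and Proposition 3.1 there is $c_0=c_0(d)>0$ such that, on each of these tori, a uniform sample satisfies
$$\operatorname{Lip}\phi\le D:=L^{1/10},\qquad\operatorname{osc}(\phi-h)\le L^{7\beta/8},\qquad|\mathcal E-f(n)|\le L^{2-\beta/8}\tag{4.2}$$
with probability at least $1-e^{-L^{c_0}}$. Here $n$ is the volume of the torus. Set
$$\gamma=\min\Big(\frac{c_0}{2d},\frac1{100}\Big),\qquad r=L^{1-\gamma},\qquad K=L^{\beta(1-\gamma/2)},\qquad\delta_0=\beta\gamma.$$
Then $K^2L^{d-2}=L^{2-\delta_0}$. Divide each block into parallelepipeds $P$ with sides of order $r$. Each torus contains $k\lesssim L^{d\gamma}$ cells.

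Let $(n_P)$ be integers with sum $n$ and $n_P=|P|+O(r^{d/2})$. The probability that $\mu(P)=n_P$ for all $P$ is at least
$$(n+1)^{-k}\exp\Big(-\sum_Pn_P\log\frac{n_P}{|P|}\Big)\ge(n+1)^{-k}\exp\Big(-\sum_P\frac{(n_P-|P|)^2}{|P|}\Big)\ge e^{-Ck\log L}.$$
We have $k\log L=o(L^{c_0})$. Therefore (4.2) still holds *with overwhelming probability*, meaning outside an event of probability smaller than every power of $1/L$, after conditioning on such counts for $\mu$ and, if $\kappa=2$, for $\nu$.

Now fix integers $n_P=|P|+O(1)$ whose sum over each block is the volume of the block. Put $n_P$ independent uniform atoms of $\mu$ in each cell. If $\kappa=2$, do the same independently for $\nu$. Use the same atoms in every copy of a block. On each of the six tori, this *stratified sample* is a uniform sample conditioned on its counts.

*Step 3: almost optimal potentials of prescribed shape.* Fix one of the tori and a smooth function $v$ with $|v|\le K$ and $|\nabla^2v|\lesssim KL^{-2}$. We claim that, with overwhelming probability, there is an admissible pair such that
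$$\operatorname{Lip}\phi\le D,\qquad v-\tfrac K2\le\phi\le\psi\le v+\tfrac K2,\qquad J(\phi,\psi)\ge F-CL^{2-\delta_0},\tag{4.3}$$
where $J$ and $F$ refer to the stratified sample.

Choose integers $n_P'=|P|-\int_P\Delta v+O(1)$ with sum $n$. Step 2 applies to them, because $Kr^dL^{-2}\le r^{d/2}$. Obtain $\mu'$ with these counts from $\mu$, by deleting the last atoms or adding fresh ones in each cell. Then $|\mu'-\mu|(\mathbb T)\lesssim KL^{d-2}$.

Put $h'=g*(\mu'-\nu)$ and $g_x=g(x-\cdot)$, and let $\bar g_x$ be the cellwise average of $g_x$. We have
$$\|g_x-\bar g_x\|_1\lesssim rL,\qquad\|g_x-\bar g_x\|_2^2\lesssim r^{2\beta}\log^2L.$$
The first bound is Poincaré's inequality in each cell. For the second, use the bound on $g$ within distance $Cr$ of $x$, and Poincaré's inequality elsewhere. With $\bar v$ the mean of $v$, it follows that
$$\mathbb Eh'(x)=-\int\bar g_x\,\Delta v+O(k\log L)=v(x)-\bar v+O(Kr/L+k\log L).$$
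By (B), $\|h'-\mathbb Eh'\|_\infty\prec r^\beta$.

These errors, as well as $L^{7\beta/8}$ and $D^2$, are smaller than $K$ by a power of $L$. By (4.2), the optimal pair $(\phi,\psi)$ of $(\mu',\nu)$ satisfies the first two conditions in (4.3) after adding a constant. The case $v=0$, $\mu'=\mu$ shows that the potential $\phi_0$ of $(\mu,\nu)$ can be normalized so that $|\phi_0|\le K$. Finally,
$$J(\phi,\psi)=F(\mu',\nu)-\int\phi\,d(\mu'-\mu)\ge F(\mu,\nu)+\int(\phi_0-\phi)\,d(\mu'-\mu)\ge F(\mu,\nu)-CK^2L^{d-2}.$$
This proves (4.3).

*Step 4: gluing.* Call either family the source and the other the target. Give signs to the target tori as follows. If the target is I, give $A_iM_j$ the sign $(-1)^{i+j}$. If it is II, give its two tori opposite signs. Give each junction the sign of the target torus that contains it. Inspection of the two lists shows:

- Each block occurs once in a positive and once in a negative target torus.
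- In the source family, one copy of each block has junction signs $(+,-)$ at its left and right ends, and the other copy has $(-,+)$.

On each source torus, apply Step 3 with a function $v$ equal to $\pm K$ within distance $cL$ of each junction of sign $\pm$. Each block then carries two pairs, $(\phi,\psi)$ and $(\tilde\phi,\tilde\psi)$, one from each source copy. On its positive target copy use $(\phi\vee\tilde\phi,\psi\vee\tilde\psi)$. On its negative target copy use $(\phi\wedge\tilde\phi,\psi\wedge\tilde\psi)$.

By (4.3), on both sides of any target junction the new pair coincides with the source pair near the same junction. So on each target torus the new pair $(\Phi,\Psi)$ is continuous, with $\operatorname{Lip}\Phi\le D$ and $\Phi\le\Psi$.

The new pair is admissible. For $|x-y|\le2D$, this holds because the constraint is preserved by maxima and by minima, and $D=o(L)$. For $|x-y|\ge2D$,
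$$\Phi(x)-\Psi(y)\le D|x-y|\le\tfrac12|x-y|^2.$$
The two copies of a block carry the same measures, and $s\vee t+s\wedge t=s+t$. The total dual value is therefore unchanged. Using each family in turn as the source, we obtain, with overwhelming probability,
$$\Big|\sum_{\mathrm I}F-\sum_{\mathrm{II}}F\Big|\lesssim L^{2-\delta_0}.\tag{4.4}$$

*Step 5: expectations.* Take expectations for the stratified sample. By (4.2), on each torus
$$\mathbb EF=f(n)+\mathbb EQ(\mu-\nu)+O(L^{2-\beta/8}).$$
By independence,
$$\mathbb EQ(\mu-\nu)=Q(\mathbb E\mu-\mathbb E\nu)+\frac\kappa2\sum_P\frac{n_P}{|P|^2}\iint_{P\times P}\big(g(0)-g(x-y)\big)\,dx\,dy.$$
The first term is $O(k^2\log L)$. By (2.1), replacing $g$ by $\Gamma_\eta$ in the second term costs $O(r^2)$. After this replacement it is a sum of contributions depending only on the individual blocks, and these cancel between the two families. So (4.4) gives (4.1). ∎

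## 5. The semi-discrete problem in every dimension

In this section $d\ge2$ and $\nu=dx$.

Let $\mu=\sum m_i\delta_{x_i}$ have mass $n$, distinct sites, and masses $m_i\in(0,1]$, all but at most four of which equal $1$. Suppose that its potential is $D$-Lipschitz, with $1\le D\le\sqrt L$. The region transported to $x_i$ is a convex polytope $A_i\subset\bar B_D(x_i)$ of volume $m_i$. The common facet of $A_i$ and $A_j$ is perpendicular to $x_j-x_i$; let $s_{ij}$ be its area. Define
$$(\mathcal Lu)_i=\sum_{j\ne i}\frac{s_{ij}}{|x_i-x_j|}(u_i-u_j),\qquad\mathfrak a(u,z)=\langle\mathcal Lu,z\rangle,\qquad\mathrm{TV}(z)=\sum_{\{i,j\}}s_{ij}|z_i-z_j|.$$
We identify a vector $z$ with the function equal to $z_i$ on $A_i$. Then $\mathrm{TV}(z)$ is its total variation.

We use the standard Hessian formula of semi-discrete transport ([KMT]; see [Fe, §2] for the periodic setting). For fixed sites, $F$ is $C^2$ on the set of positive mass vectors with sum $n$. Its gradient is $(\phi(x_i))_i$ modulo constants, and its Hessian on zero-sum vectors is $\mathcal L^{-1}$. Feng [Fe] used this formula to bound the interaction of two replacements. We need the asymptotic value of that interaction.

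For a function $\varphi$, put $\hat\varphi_i=\varphi(x_i)$. Apply the divergence theorem in each cell, and compare the normal derivative on a facet with $(\varphi(x_j)-\varphi(x_i))/|x_j-x_i|$. This gives
$$\Big|\mathfrak a(\hat\varphi,z)+\int z\,\Delta\varphi\Big|\le\mathrm{TV}(z)\,\max_{i:\,z_i\ne0}\ \operatorname*{osc}_{\bar B_{2D}(x_i)}\nabla\varphi .\tag{5.1}$$
This is the usual consistency estimate for finite volume schemes [EGH]. The next lemma uses Stampacchia's level-set method.

**Lemma 5.1.** *Suppose that $|\{e>t_0\}|\le n/2$, and that $\mathfrak a(e,z)\le A\,\mathrm{TV}(z)$ for all $z\ge0$ supported in $\{e>t_0\}$, where $A>0$. Then*
$$\max e\le t_0+CD^dA\big(1+|\{e>t_0\}|^{1/d}\big).$$

*Proof.* Let $\omega(t)=|\{e>t\}|$. Take $t\ge t_0$ with $\omega(t)\ge1$, and put $z=(e-t)_+$. Its support contains at most $5\omega(t)$ cells. By convexity, each cell satisfies $\sum_js_{ij}|x_i-x_j|\lesssim D^d$. By Cauchy–Schwarz,
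$$\mathrm{TV}(z)^2\lesssim D^d\omega(t)\,\mathfrak a(z,z)\le D^d\omega(t)\,\mathfrak a(e,z)\le D^d\omega(t)A\,\mathrm{TV}(z).$$
The coarea formula and the isoperimetric inequality now give, for $t'>t$,
$$(t'-t)\,\omega(t')^{1-1/d}\lesssim D^dA\,\omega(t).$$
So $\omega$ is at least halved when $t$ increases by $CD^dA\,\omega(t)^{1/d}$. Summing a geometric series, we find $t_1\in[t_0,\,t_0+CD^dA\,\omega(t_0)^{1/d}]$ with $\omega(t_1)<1$. At most four cells lie above the level $t_1$.

If $t\ge t_0$ and $\{e>t\}$ is nonempty, test the hypothesis with its indicator. This gives adjacent cells with $e_j\le t<e_i$ and $e_i-e_j\le2DA$. Using this at most four times, we get $\max e\le t_1+8DA$. ∎

**Lemma 5.2.** *Let $\sigma=\delta_{x_1}-\delta_{x_2}$. Let $u$ solve $\mathcal Lu=\sigma$ with $\int u=0$, and let $U=G*\sigma$. Then*
$$\|u-U\|_{L^1}\lesssim D^{d+1}L\log L.\tag{5.2}$$
*Suppose also that $m_i=1$ for $i>4$, and that $R=\operatorname{dist}(\{x_1,x_2\},\{x_3,x_4\})\ge C_1D^d\log L$, with $C_1$ large. Then*
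$$|u_i-U(x_i)|\lesssim(D\log L)^C\,LR^{-d}\qquad(i=3,4).\tag{5.3}$$

*Proof.* Let $\xi$ have mean zero and $|\xi|\le1$, and put $\varphi=G*\xi$. The kernel bounds show that $\nabla\varphi$ oscillates by $O(D\log L)$ on balls of radius $2D$. Let $\zeta$ solve $(\mathcal L\zeta)_i=\int_{A_i}\xi$. By (5.1),
$$|\mathfrak a(\zeta-\hat\varphi,z)|\lesssim D\log L\;\mathrm{TV}(z)\quad\text{for all }z.$$
Apply Lemma 5.1 to $\pm(\zeta-\hat\varphi)$, with $t_0$ a median. This gives $\operatorname{osc}(\zeta-\hat\varphi)\lesssim D^{d+1}L\log L$. By symmetry of $\mathcal L$ and $G$, we have $\int(u-U)\xi=\langle\sigma,\zeta-\hat\varphi\rangle$. Since $u-U$ has mean zero, (5.2) follows.

For (5.3), center all balls at $x_3$; the argument for $x_4$ is the same. For sites in $B_{R/2}$, put $e_i=u_i-U(x_i)$. On $B_{3R/4}$ the function $U$ is harmonic, with $|\nabla U|\lesssim R^{1-d}$ and $|\nabla^2U|\lesssim R^{-d}$. So (5.2) and (5.1) give
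$$\sum_{x_i\in B_{R/2}}m_i|e_i|\le I:=CD^{d+1}L\log L,\qquad|\mathfrak a(e,z)|\lesssim DR^{-d}\,\mathrm{TV}(z),$$
the latter for $z$ supported on sites in $\bar B_{R/4}$.

Let $M(s)=\max\{|e_i|:x_i\in\bar B_s\}$. We have $M(R/4)\le L^C$. Indeed, $|u_i|\le\|u\|_{L^1}\le L^C$ on cells of mass one. The maximum principle extends this bound to $x_3,x_4$, which are not adjacent to $x_1$ or $x_2$.

Put $N=\lceil C_2\log L\rceil$, $\ell=R/(4N)$ and $\rho=c_2\ell D^{-d}$, with $C_2$ large and $c_2$ small. If $C_1$ is large enough, then $\rho\ge1$ and $\ell\ge4D$.

Fix $0\le s\le R/4-\ell$. Choose $b\ge0$ that vanishes on $\bar B_s$, equals $M(s+\ell)$ outside $B_{s+\ell/2}$, and has $\operatorname{Lip}b\le2M(s+\ell)/\ell$. Let $\tilde e$ equal $\pm e-\hat b$ at the sites in $\bar B_{s+\ell}$, and zero elsewhere. Every site with $\tilde e>0$ has all its neighbors in $\bar B_{s+\ell}$. Moreover,
$$|\mathfrak a(\hat b,z)|\le\operatorname{Lip}(b)\,\mathrm{TV}(z),\qquad|\{\tilde e>I\rho^{-d}\}|\le\rho^d\le n/2.$$
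Lemma 5.1 therefore gives
$$M(s)\le I\rho^{-d}+CD^d\rho\Big(DR^{-d}+\frac{M(s+\ell)}\ell\Big)\le\tfrac12M(s+\ell)+I\rho^{-d}+DR^{1-d}.$$
Iterating $N$ times from $s=0$ proves (5.3). ∎

Now let $\mu$ consist of $n$ distinct unit atoms. Let $\sigma_1=\delta_{x_1}-\delta_{x_2}$ and $\sigma_2=\delta_{x_3}-\delta_{x_4}$ move two of them to distinct new positions. Let $R$ be the distance between the supports of $\sigma_1$ and $\sigma_2$, and write
$$\square\mathcal E=\mathcal E(\mu+\sigma_1+\sigma_2)-\mathcal E(\mu+\sigma_1)-\mathcal E(\mu+\sigma_2)+\mathcal E(\mu).$$

**Lemma 5.3.** *If these four measures are within $W_\infty$-distance $\lambda\ge1$ of $dx$, then*
$$|\square\mathcal E|\lesssim(\lambda\log L)^C\,L\,(1+R)^{-d}.$$

*Proof.* For $s,t\in[0,1]$, the measure $\mu+s\sigma_1+t\sigma_2$ is a convex combination of the four. By Lemma 2.2, its potential is $D$-Lipschitz with $D=C\lambda\log L$. Duality then gives $|\square\mathcal E|\lesssim DL$, which suffices if $R<C_1D^d\log L$.

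Otherwise $D\le\sqrt L$. By the Hessian formula and continuity of $F$ up to the boundary of the square,
$$\square\mathcal E=\int_0^1\!\!\int_0^1\langle\sigma_2,\mathcal L_{s,t}^{-1}\sigma_1\rangle\,ds\,dt-\int g*\sigma_1\,d\sigma_2 .$$
The mean value property gives $g*\sigma_1=G*\sigma_1$ on the support of $\sigma_2$. Now apply (5.3). ∎

**Proposition 5.4.** *Let $\kappa=1$, and let $\Lambda'\subset\Lambda$ have index $k$. Then, for every $\varepsilon>0$,*
$$|\theta(\Lambda')-\theta(\Lambda)|\lesssim_{k,\varepsilon}L^{1-d+\varepsilon}.$$

*Proof.* Let $z_1,\dots,z_k$ represent $\Lambda/\Lambda'$, and let $X_1,\dots,X_n$ be independent and uniform on $\mathbb T'=\mathbb R^d/\Lambda'$. The configuration $\{X_i+z_j\}$ is the lift of a uniform sample on $\mathbb T$.

Lifting multiplies $F$ by $k$, because plans and admissible pairs both lift. It also multiplies $Q$ by $k$, because $G_{\mathbb T}=\sum_jG_{\mathbb T'}(\cdot+z_j)$. So this configuration has $\mathbb E\mathcal E=kn\,\theta(\Lambda)$.

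Replace its atoms one at a time by fresh uniform points, taking $j=k,\dots,1$ for each $i$. At the end, $\mathbb E\mathcal E=kn\,\theta(\Lambda')$.

Consider the step that replaces $X_i+z_j$ by a fresh point $Y$. If the remaining atoms $X_i+z_a$, $a<j$, had first been replaced by fresh points $Y_a$, this step would have mean increment zero. Making those replacements one at a time expresses the actual mean increment as a signed sum of $j-1$ terms $\mathbb E\,\square\mathcal E$. In each term, the two supports are $\{X_i+z_a,Y_a\}$ and $\{X_i+z_j,Y\}$.

One of the four distances between these supports is $|z_a-z_j|\gtrsim L$. The other three are distances between independent uniform points. Hence $\mathbb E(1+R)^{-d}\lesssim L^{-d}\log L$. Lemma 2.1 applies to every configuration involved, so $\lambda\prec1$. By Lemma 5.3, each of the $kn$ steps changes the mean by $O(L^{1-d+\varepsilon})$. ∎

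## 6. Proof of the theorems

### Proof of Theorem 1

Put $\delta_1=\delta_0$ if $\kappa=2$. If $\kappa=1$, let $\delta_1$ be any number in $(0,1)$. For a sublattice $\Lambda'\subset\Lambda$ of fixed index,
$$|\theta(\Lambda')-\theta(\Lambda)|\lesssim L^{2-d-\delta_1}.\tag{6.1}$$
For $\kappa=1$ this is Proposition 5.4. For $\kappa=2$, use the Smith normal form and apply Proposition 4.1 at most $d$ times.

Apply (6.1) along $\Lambda\supset2\Lambda\supset4\Lambda\supset\cdots$. For every lattice of integer covolume, the limit $\theta_\infty(\Lambda)=\lim_j\theta(2^j\Lambda)$ exists, and
$$|\theta(\Lambda)-\theta_\infty(\Lambda)|\lesssim L^{2-d-\delta_1}.\tag{6.2}$$
By (6.1), $\theta_\infty$ is unchanged on passing to a sublattice of finite index. We show that it is constant.

Let $H$ be the set of $A\in SL_d(\mathbb R)$ such that $\theta_\infty(BA\mathbb Z^d)=\theta_\infty(B\mathbb Z^d)$ whenever $|\det B|$ is a positive integer. This is a group containing $SL_d(\mathbb Z)$. We claim that it contains every positive diagonal matrix $A$ of determinant one.

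*The case $d\ge3$.* If $A$ is rational, the two lattices have a common sublattice of finite index, so $A\in H$. By (2.1) and (2.2), $\theta_\infty+\frac\kappa2\Gamma_\eta(0)$ is the limit of $\mathbb EF/n$. A volume-preserving linear map $T$ multiplies $F$ by at most $\|T\|^2$. So $\theta_\infty(BA\mathbb Z^d)$ is continuous in $A$, and the claim follows.

*The case $d=2$.* Let $A=\operatorname{diag}(t,1/t)$, $n_j=4^j|\det B|$ and $t_j=\lceil tn_j\rceil/n_j$. Multiply the first column of $2^jB$ by $t_j$, and then the second by $1/t_j$. All covolumes are integers, so Proposition 4.1 shows that $\theta$ changes by $o(1)$ as $j\to\infty$.

Replacing $t_j$ by $t$ amounts to a volume-preserving linear map $\mathrm{Id}+O(1/n_j)$. This changes $\mathbb EF/n_j$ by $o(1)$, because $\mathbb EF/n_j\lesssim n_j^\varepsilon$ by (2.4). It changes $g(0)$ by $o(1)$, by (2.1), scaling, and continuity of $\mathcal R$. The claim follows from (2.2).

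Conjugating the elementary matrices $\mathrm{Id}\pm E_{ij}$ by positive diagonal matrices gives every $\mathrm{Id}+tE_{ij}$ with $t\ne0$. These generate $SL_d(\mathbb R)$. Thus $\theta_\infty$ depends only on the covolume. It is also unchanged when the covolume is multiplied by an integer, so it is constant.

Now take $L=n^{1/d}$ and $\Lambda=L\Lambda_0$. Then $\mathcal W_{n,\kappa}=2F/(nL^2)$. By (2.1), (2.2) and (6.2),
$$\mathbb E\mathcal W_{n,\kappa}=L^{-2}\big(c_{d,\kappa}+\kappa\,\mathcal R(L\Lambda_0)\big)+O(L^{-d-\delta_1}),\qquad c_{d,\kappa}:=2\theta_\infty+\kappa\,\Gamma_\eta(0).$$
By scaling, $\mathcal R(L\Lambda_0)=L^{2-d}\mathcal R(\Lambda_0)$ for $d\ge3$, and $\mathcal R(L\Lambda_0)=\mathcal R(\Lambda_0)+\frac1{2\pi}\log L$ for $d=2$. This proves the theorem with $\delta=\delta_1/d$. ∎

### Proof of Theorem 2

We keep $L=n^{1/d}$ and $\Lambda=L\Lambda_0$.

(a) By Proposition 3.1 and the Fourier expansion of $Q$,
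$$n(\mathcal W_{n,\kappa}-\mathbb E\mathcal W_{n,\kappa})=\sum_{k\in\Lambda_0^*\setminus\{0\}}\hat\eta(k/L)^2\,\frac{|Z_k|^2-\kappa}{4\pi^2|k|^2}+O_\prec(L^{-\beta/7}),$$
where $Z_k=n^{-1/2}\int e^{2\pi ik\cdot x/L}\,d(\mu-\nu)$. Any finite set of the $Z_k$ converges to complex Gaussians of variance $\kappa$, independent apart from the relation $Z_{-k}=\bar Z_k$. The terms with $|k|>M$ form a degenerate $U$-statistic of variance $O(\sum_{|k|>M}|k|^{-4})$, uniformly in $n$. Since $d\le3$, this tends to zero as $M\to\infty$, and (a) follows.

(b) On the rescaled torus, the optimal map is $\mathrm{id}+\nabla\psi$. The quantity to be bounded equals $-L^{-d-2}Z$, where
$$Z=\int(\operatorname{div}\xi)(y/L)\,(\psi-G*\mu)(y)\,dy .$$
Translation invariance gives $\mathbb EZ=0$.

Resample one atom, and interpolate linearly along $\mu+s\sigma$. By the Hessian formula, $\partial_s\psi$ equals, up to a constant, the function $u$ of Lemma 5.2. Hence (5.2) and Lemmas 2.1–2.2 show that $Z$ changes by $O_\prec(L)$. By (M), $Z\prec L^{1+d/2}$, which proves (b). ∎
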